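# Gaussian sequence approximations of covariance estimation: the threshold $d^4=o(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when a sample of size $n$ from a centered $d$-variate normal law, with unknown and well conditioned covariance matrix, is asymptotically equivalent in Le Cam's sense to a Gaussian sequence model. The mean of the sequence model may be an arbitrary function of the covariance matrix. Such a model exists if and only if $d^4/n\to0$, although the sample covariance matrix is Gaussian in total variation as soon as $d^3/n\to0$. The proof combines a dimension-free rigidity theorem for Gaussian shifts with a lower bound on the second Fréchet derivative of variance stabilizing maps. Consequences for matrix denoising models and banded matrices are given.

## 1. Introduction

Let $S_d$ be the space of real symmetric $d\times d$ matrices with the Frobenius norm $\|\cdot\|$. Fix $0<a<b<\infty$ and put
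$$\Theta_d=\{\Sigma\in S_d:\ aI\le\Sigma\le bI\}.$$
The *covariance experiment* $\mathcal E_{n,d}$ consists of i.i.d. observations $X_1,\dots,X_n\sim N(0,\Sigma)$ with $\Sigma\in\Theta_d$. For any map $\psi:\Theta_d\to\ell^2$, the *Gaussian sequence model* $\mathcal G(\psi)$ consists of
$$Y_k=\psi_k(\Sigma)+Z_k,\qquad Z_k\ \text{i.i.d. }N(0,1),\quad k\in\mathbb N. \tag{1}$$
Up to a choice of coordinates, this covers every Gaussian shift experiment with a separable parameter image, including white noise and matrix denoising models.

The deficiency of an experiment $(P_\theta)$ with respect to $(Q_\theta)$ is $\inf_K\sup_\theta\mathrm{TV}(KP_\theta,Q_\theta)$, where $K$ ranges over Markov kernels and $\mathrm{TV}(P,Q)=\sup_A|P(A)-Q(A)|$. The *Le Cam distance* $\Delta$ is the larger of the two deficiencies. If $\Delta\to0$, the experiments are called asymptotically equivalent, and procedures for bounded losses transfer from one to the other [15]. We ask for which $d=d_n$ covariance estimation can be reduced to a model (1) in this sense.

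For $d=1$ the answer is classical. The delta method shows that the logarithm stabilizes the variance, and $\psi(\Sigma)=\sqrt{n/2}\,\log\Sigma$ works. Scalar variance stabilization also underlies the equivalence theorems for density estimation [16], generalized linear models [10] and spectral density estimation [9], which followed the result of Brown and Low [3] on regression.

For vector parameters, a variance stabilizing change of coordinates need not exist [12]. However, (1) allows additional coordinates, and it allows $\psi$ to be irregular and to depend on $n$. To the best of our knowledge, the range of dimensions in which some $\psi$ works has not been determined.

**The threshold.** Theorem 2.1 shows that
$$\inf_\psi\Delta(\mathcal E_{n,d},\mathcal G(\psi))\to0\quad\Longleftrightarrow\quad d^4/n\to0.$$
The main work is the necessity, which has two parts. We first show that equivalence forces a smoothed version of $\sqrt{2/n}\,\psi$ to be almost isometric for the Fisher metric, with a second derivative of Hilbert–Schmidt norm $o(\sqrt n)$. We then show that the negative curvature of this metric forces the same norm to be at least of order $d^2$.

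**Relation to earlier results.** Jiang and Li [13] and Bubeck, Ding, Eldan and Rácz [5] proved that a normalized Wishart matrix is Gaussian in total variation when $d^3/n\to0$. This gives Gaussian shift approximations on neighborhoods large enough to contain the sample covariance matrix with high probability (Proposition 2.2). In the same regime, the spiked covariance and spiked Wigner models with weak spikes are equivalent [2, Section 7]. Our theorem shows that for $n^{1/4}\lesssim d\ll n^{1/3}$ the local approximations cannot be assembled into any global Gaussian shift.

Butucea, Meister and Rohde [7] consider a Gaussian vector of length $N$ whose covariance lies near a $K$-dimensional linear space, assuming $K^{10}\log N=o(N)$. In our setting this condition reads $d^{19}\log n=o(n)$. Their general scheme produces a conditionally Gaussian model whose covariance depends on a random localizing matrix.

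Our positive result uses the square root of the density as the mean, following Le Cam [14] and Nussbaum [16], together with the sample splitting argument of [16]. Nonequivalence results such as [4] exclude one specified Gaussian model, whereas we have to exclude all of them.

Section 2 states the results and Section 3 gives two applications. The proofs are in Section 4. Two appendices collect facts on Gaussian measures and on derivatives of the matrix exponential.

## 2. Main results

Rescaling the observations, we may assume $a<1<b$. We fix $\tau\in(0,1/2)$ with $[1-2\tau,1+2\tau]\subset[a,b]$ and set
$$B_\tau=\{\Sigma\in S_d:\ \|\Sigma-I\|_{\rm op}\le\tau\}.$$
For vectors, matrices and multilinear maps, $\|\cdot\|$ is the Euclidean (Hilbert–Schmidt) norm. The standard Gaussian measure of a Euclidean space is $\gamma$, and $\|\cdot\|_p$ is the $L^p$ norm. The constants $c,C>0$ never depend on $n$ or on a dimension.

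### 2.1. Asymptotic equivalence for the covariance experiment

**Theorem 2.1 (Threshold for global equivalence).** *Let $n\to\infty$ and let $d=d_n\ge1$ be arbitrary. There are maps $\psi_n:\Theta_d\to\ell^2$ with $\Delta(\mathcal E_{n,d},\mathcal G(\psi_n))\to0$ if and only if $d^4/n\to0$. In that case one may take*
$$\psi_n(\Sigma)=2\sqrt{n\,p_\Sigma}\in L^2(\mathbb R^d)\cong\ell^2, \tag{2}$$
*where $p_\Sigma$ is the density of $N(0,\Sigma)$.*

For comparison, and for use in the proofs, we record what follows from [5, 13]. Define the operator $V_\Sigma$ on $S_d$ by $V_\Sigma h=\Sigma h\Sigma$. The Fisher metric of one observation is $\frac12\langle h,V_\Sigma^{-1}h\rangle$.

**Proposition 2.2 (Local equivalence).** *Suppose that $d^3/n\to0$ and $d\rho_n^2\to0$. Uniformly in $\Sigma_0\in\Theta_d$, the restriction of $\mathcal E_{n,d}$ to $\|\Sigma-\Sigma_0\|\le\rho_n$ is asymptotically equivalent to one observation from*
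$$N\big(\sqrt{n/2}\,(\Sigma-\Sigma_0),\,V_{\Sigma_0}\big).$$

### 2.2. Rigidity of Gaussian shifts

Gaussian shifts at Le Cam distance zero have isometric sets of means; see [15], and [11] for the comparison of linear models. We need a stable version of this fact that is free of the dimension. For a Lipschitz map $\psi:\mathbb R^m\to\mathbb R^{m'}$ and $G\sim\gamma$, write
$$\psi(u)=\mathbb E\psi(G)+Au+r(u),\qquad A=\mathbb E\,D\psi(G). \tag{3}$$
Thus $r$ is the part of the Hermite expansion of $\psi$ of degree at least two.

**Theorem 2.3 (Rigidity).** *Fix $L\ge1$. Let $\psi_n:\mathbb R^{m_n}\to\mathbb R^{m_n'}$ be $L$-Lipschitz, let $L^{-1}I\le V_n\le LI$, and let $U_n\subset\mathbb R^{m_n}$ be centered balls with $\gamma(U_n)\to1$. Suppose that*
$$\Delta\Big(\{N(\theta,V_n)\}_{\theta\in U_n},\ \{N(\psi_n(\theta),I)\}_{\theta\in U_n}\Big)\to0.$$
*Then the terms of (3) satisfy $\|r_n\|_2\to0$ and $\|A_n^tA_n-V_n^{-1}\|_{\rm op}\to0$.*

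**Remark 2.1.** Two-point tests control $\psi_n$ only at bounded distances. The theorem gives an affine approximation with absolute error $o(1)$ at points whose mutual distance is of order $\sqrt{m_n}$.

### 2.3. Second derivatives of variance stabilizing maps

**Theorem 2.4 (Curvature bound).** *Fix $L\ge1$ and let $d\to\infty$. Let $F=F_d$ be $C^2$ maps from $S_d$ to Euclidean spaces such that $\|DF\|_{\rm op}\le L$ and $\|D^2F\|\le Ld^3$ on $S_d$, and*
$$\sup_{\Sigma\in B_\tau}\big\|DF(\Sigma)^tDF(\Sigma)-V_\Sigma^{-1}\big\|_{\rm op}\to0. \tag{4}$$
*Then $\sup_{B_\tau}\|D^2F\|\ge c\,d^2$ for all large $d$, where $c>0$ depends only on $\tau$.*

The next statement connects this bound with the statistical problem.

**Proposition 2.5 (Smoothing the mean).** *Suppose that $d^3/n\to0$ and $\Delta(\mathcal E_{n,d},\mathcal G(\psi_n))\to0$. For large $n$ there are smooth maps $F_n$ from $S_d$ to a finite dimensional subspace of $\operatorname{span}\psi_n(\Theta_d)$ which satisfy (4) and*
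$$\sup_{S_d}\|DF_n\|_{\rm op}\le C,\qquad \sup_{S_d}\|D^2F_n\|\le Cd\sqrt n,\qquad \sup_{B_\tau}\|D^2F_n\|=o(\sqrt n).$$

## 3. Applications

### 3.1. Structured covariance matrices

**Corollary 3.1.** *In any ambient dimension, let the parameter set contain all block matrices $\Sigma'\oplus I$ with $\Sigma'\in S_k$ and $\|\Sigma'-I\|_{\rm op}\le\tau$, where $k=k_n$. If the covariance experiment on this set is asymptotically equivalent to a Gaussian sequence model, then $k^4/n\to0$.*

*Proof.* Restriction of the parameter set does not increase $\Delta$. On the block matrices, the first $k$ coordinates of the observations are sufficient. Apply Theorem 2.1 with $a=1-\tau$ and $b=1+\tau$. ∎

In particular, no equivalent sequence model exists for the matrices in $\Theta_d$ with bandwidth $k$, or with at most $k$ nonzero entries per row, when $cn^{1/4}\le k\le d$. The same holds if the constraint is placed on $\Sigma^{-1}$.

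### 3.2. Matrix denoising

The natural analogue of the scalar result would be an observation of $\sqrt{n/2}\,\log\Sigma$ plus a standard Gaussian element of $S_d$. No model of this shape works, however large the sample.

**Corollary 3.2.** *If $d_n\ge2$ and $\psi_n:\Theta_d\to S_d$ are arbitrary maps, then $\Delta(\mathcal E_{n,d},\mathcal G(\psi_n))\not\to0$.*

*Proof.* Otherwise Theorem 2.1 and Proposition 2.5 give smooth maps $F_n:S_d\to S_d$ satisfying (4). The metric $\langle h,V_\Sigma^{-1}h\rangle$ has geodesically convex balls and distance
$$\varrho(\Sigma,\Sigma')=\|\log(\Sigma^{-1/2}\Sigma'\Sigma^{-1/2})\|,$$
see [1, Chapter 6]. Its ball of radius $R=\log(1+\tau)$ about $I$ lies in $B_\tau$.

On this ball $F_n$ is a local diffeomorphism which changes lengths by a factor $1+o(1)$. Lifting rays from $F_n(I)$ gives a $(1+o(1))$-Lipschitz right inverse on the Euclidean ball of radius $R/2$. By uniqueness of lifts, it is also a left inverse on the $\varrho$-ball of radius $R/4$. So $F_n$ is $(1+o(1))$-bi-Lipschitz there.

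Let $E_{ij}$ denote the matrix units. For a small fixed $t>0$, put $A=t(E_{11}-E_{22})$ and $B=t(E_{12}+E_{21})$. Letting $n\to\infty$ shows that $I,e^A,e^{-A},e^B$ embed isometrically in $\mathbb R^3$. Their distances are
$$\varrho(I,e^{\pm A})=\varrho(I,e^B)=\sqrt2\,t,\qquad \varrho(e^A,e^{-A})=2\sqrt2\,t,\qquad \varrho(e^{\pm A},e^B)=\sqrt2\,u,$$
where $\cosh u=\cosh^2t$. The theorem of Pythagoras forces $u=\sqrt2\,t$. This is false, since $\cosh^2t-\cosh(\sqrt2\,t)=t^4/6+O(t^6)$. ∎

## 4. Proof of Theorems 2.1, 2.3 and 2.4

Sections 4.1 and 4.2 prove Theorem 2.3. We construct three random collinear parameters at which the second difference of $\psi$ correlates with part of the noise, and then show that equivalence forbids such a correlation. Section 4.3 proves Theorem 2.4. Sections 4.4 and 4.5 prove the two propositions and Theorem 2.1.

### 4.1. A random second difference

**Lemma 4.1.** *Let $r:\mathbb R^m\to\mathbb R^{m'}$ have only Hermite components of degree at least two, with $\|r\|_2=\beta>0$ and $\|r\|_4\le B$. Let $s\in(0,1]$ and $V\ge L^{-1}I$. There are constants $\kappa\in(0,1)$ and $c_1>0$, depending only on $\beta,B,L$, with the following property.*

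*One can construct independent standard Gaussian vectors $\xi\in\mathbb R^{m'}$ and $G,\zeta\in\mathbb R^m$, and a random vector $W\in\mathbb R^m$ with $(\xi,G,W)$ independent of $\zeta$, such that for $X=sG+(V/2)^{1/2}\zeta$:*

*(i) for $|t|\le1$ and every measurable $f\ge0$,*
$$\mathbb Ef(\xi,G+tW,X)\le\big(2\,\mathbb Ef(\xi,G,X)^2\big)^{1/2};$$

*(ii)* $\mathbb E\big\langle\xi,\ \kappa\,r(G+W)+r(G-\kappa W)-(1+\kappa)r(G)\big\rangle\ge c_1$.

*Proof.* Put $\varphi(u)=\langle\xi,r(u)\rangle$. Then $\mathbb E\varphi(G)=0$, $\mathbb E\varphi(G)^2=\beta^2$ and $\mathbb E\varphi(G)^4\le3B^4$.

*Step 1: second derivatives at all scales.* Write $G=\sum_{j=1}^{J+1}\sqrt{w_j}\,G_j$, where the $G_j$ are independent standard Gaussians, $w_j=2^{-j}$ for $j\le J$, and $w_{J+1}=2^{-J}$. Let $\mathcal F_j=\sigma(\xi,G_1,\dots,G_j)$ and
$$T_j=\mathbb E\big[\varphi(G)(G_jG_j^t-I)\mid\mathcal F_{j-1}\big],\qquad j\le J.$$
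The component of $\varphi(G)$ of Hermite degree two in $G_j$ and degree zero in the later variables is $\frac12(G_j^tT_jG_j-\operatorname{tr}T_j)$. Its conditional second moment is $\frac12\|T_j\|^2$.

Let $r_k$ be the component of $r$ of degree $k$. Its squared norm is distributed among the multidegrees in $(G_j)$ according to the multinomial law with weights $(w_j)$. Hence
$$\mathbb E\|T_j\|^2=\sum_{k\ge2}k(k-1)\,4^{-j}(1-2^{1-j})^{k-2}\,\|r_k\|_2^2.$$
If $k\le2^{j-1}<2k$, the coefficient is at least $1/(32e)$. We can therefore choose $J$ with $\sum_{j\le J}\mathbb E\|T_j\|^2\ge\beta^2/100$. No constant below depends on $J$.

Let $T_j^+$ be the positive part of $T_j$ and let $Q=\sum_{j\le J}\|T_j^+\|^2$. The symmetry $\xi\mapsto-\xi$ gives $\mathbb EQ\ge\beta^2/200$. Moreover, $Q$ is at most twice the predictable quadratic variation of the martingale $\mathbb E[\varphi(G)\mid\mathcal F_j]$. The inequality $\mathbb E\langle M\rangle_J^2\le C\,\mathbb EM_J^4$ for martingales [6] gives $\mathbb EQ^2\le C$.

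Thus there is a constant $R$ with $\mathbb E[Q1_{\{Q\le R\}}]\ge\beta^2/400$. Set
$$H_j=R^{-1/2}\,T_j^+\,1\Big\{\sum_{i\le j}\|T_i^+\|^2\le R\Big\}=:h_j(\xi,G_1,\dots,G_{j-1}).$$
The functions $h_j$ take positive semidefinite values and satisfy $\sum_j\|h_j\|^2\le1$ identically. Also
$$\sum_j\mathbb E\langle H_j,T_j\rangle\ge c_0:=\frac{\beta^2}{400\sqrt R}. \tag{5}$$

*Step 2: the perturbation.* Let $0<\lambda\le1/(2+4L)$, and take further independent standard Gaussians $G_j',\zeta_j$. Define recursively
$$M_j=h_j(\xi,G_1+W_1,\dots,G_{j-1}+W_{j-1}),\qquad W_j=(\lambda M_j)^{1/2}G_j',$$
with $M_{J+1}=0$. Put $W=\sum_j\sqrt{w_j}\,W_j$ and $\zeta=\sum_j\sqrt{w_j}\,\zeta_j$. Then $X=\sum_j\sqrt{w_j}\,X^{(j)}$, where $X^{(j)}=sG_j+(V/2)^{1/2}\zeta_j$.

Given $X^{(j)}$, the vector $G_j$ is Gaussian with covariance
$$\Gamma=(I+2s^2V^{-1})^{-1}\ge(1+2L)^{-1}I.$$
Given $X^{(j)}$, $\xi$ and all variables with index below $j$, the vector $G_j+tW_j$ is Gaussian with the same mean and with covariance $\Gamma+\lambda t^2M_j$.

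Apply (A.2) and Lemma A.1 to the pairs $(G_j+tW_j,X^{(j)})$, and then pass to their weighted sums. This gives
$$1+\chi^2\big(\mathcal L(\xi,G+tW,X)\mid\mathcal L(\xi,G,X)\big)\le\exp\big((1+2L)^2\lambda^2t^4\big)\le2.$$
The Cauchy–Schwarz inequality now yields (i), and also
$$|\mathbb E\varphi(G-\kappa W)|\le C\lambda\kappa^2. \tag{6}$$

*Step 3: the gain.* Let $\pi_j$ be the density of $N(0,I+\lambda H_j)$ with respect to $\gamma$, evaluated at $G_j$. Then $\Lambda_j=\prod_{i\le j}\pi_i$ is a martingale with $\Lambda_0=1$. The recursive definition of $W$ gives
$$\mathbb E\varphi(G+W)=\mathbb E[\varphi(G)\Lambda_J].$$

The component of $\pi_j$ of degree two in $G_j$ is $\ell_j=\frac\lambda2(G_j^tH_jG_j-\operatorname{tr}H_j)$. By (A.2),
$$\mathbb E[(\pi_j-1)^2\mid\mathcal F_{j-1}]=\tfrac12\lambda^2\|H_j\|^2+O(\lambda^4\|H_j\|^4).$$
The first term is the conditional second moment of $\ell_j$, so
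$$\mathbb E[(\pi_j-1-\ell_j)^2\mid\mathcal F_{j-1}]\le C\lambda^4\|H_j\|^4.$$
Lemma A.1 and Doob's inequality give $\mathbb E\max_j(\Lambda_j-1)^2\le C\lambda^2$. Both sums on the right of
$$\Lambda_J-1-\sum_j\ell_j=\sum_j(\Lambda_{j-1}-1)(\pi_j-1)+\sum_j(\pi_j-1-\ell_j)$$
consist of martingale differences. Since $\sum_j\|H_j\|^2\le1$, each sum has $L^2$ norm at most $C\lambda^2$. Together with (5), this shows
$$\mathbb E\varphi(G+W)\ge\tfrac12c_0\lambda-C\lambda^2.$$
Fix $\lambda$ so that the right side is at least $c_0\lambda/4$. By (6), the expectation in (ii) is at least $\kappa c_0\lambda/4-C\lambda\kappa^2$. This is positive for a small fixed $\kappa$. ∎

### 4.2. Proof of Theorem 2.3

We drop the index $n$. Choose a kernel $K$ from the linear to the nonlinear experiment, and a kernel $K'$ in the opposite direction, both with error at most $\varepsilon\to0$ on $U$. By adding sufficiently small Gaussian noise to their outputs, we may assume that they have bounded positive Lebesgue densities.

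For all $\theta\in\mathbb R^m$ and $y\in\mathbb R^{m'}$, let
$$f_\theta,\quad g_y,\quad f'_y,\quad g'_\theta$$
be the densities of $KN(\theta,V)$, $N(y,I)$, $K'N(y,I)$ and $N(\theta,V)$, respectively.

*Step 1: three collinear parameters.* Suppose that $\|r\|_2\ge\beta>0$ along a subsequence. The $L^2(\gamma)$ distance of $u\mapsto\psi(su)$ from the affine maps is continuous in $s$ and vanishes at $s=0$. Choose $s\in(0,1]$ at which it equals $\beta$.

In Steps 1–4, $r$ denotes the remainder in (3) for this rescaled map. It is $2L$-Lipschitz, so the Gaussian Poincaré inequality gives $\operatorname{Var}\|r(G)\|^2\le16L^2\beta^2$. Thus $\|r\|_4\le C$, and Lemma 4.1 applies with constants independent of $n$.

Put $p=\kappa/(1+\kappa)$, $q=1-p$, and
$$\theta_0=sG,\qquad\theta_1=s(G+W),\qquad\theta_2=s(G-\kappa W),\qquad y_i=\psi(\theta_i).$$
Then $\theta_0=p\theta_1+q\theta_2$. Define
$$v=py_1+qy_2-y_0,\qquad\alpha=\tfrac{pq}2\|V^{-1/2}(\theta_1-\theta_2)\|^2,\qquad\alpha'=\tfrac{pq}2\|y_1-y_2\|^2.$$
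These quantities are measurable with respect to $\mathcal A=\sigma(\xi,G,W)$. The affine part of $\psi$ cancels in $v$, so Lemma 4.1 gives
$$\mathbb E\langle\xi,v\rangle\ge c_1/2,\qquad\mathbb E\|v\|^2+\mathbb E\langle\xi,v\rangle^2\le C. \tag{7}$$

Let $Z\in\mathbb R^{m'}$ and $\zeta'\in\mathbb R^m$ be new independent standard Gaussians, and put
$$\bar Y=y_0+Z/\sqrt2,\qquad Y=\bar Y-\xi/\sqrt2,\qquad X^\pm=X\pm(V/2)^{1/2}\zeta'.$$
Given $\theta_0$, the vector $Y$ has law $N(y_0,I)$. Given $\mathcal A$, the vectors $X^\pm$ are independent with law $N(\theta_0,V)$. We claim that for $i=0,1,2$,
$$\log\frac{f_{\theta_i}(Y)}{g_{y_i}(Y)}=o_P(1),\qquad\log\frac{f'_{y_i}(X^+)}{g'_{\theta_i}(X^+)}=o_P(1). \tag{8}$$

For $i=0$, both ratios are within $2\varepsilon+2\gamma(U^c)$ of $1$ in $L^1$. For $i=1,2$, the second assertion then follows from Lemma 4.1(i).

For the first assertion, apply $K$ independently to $X^+$ and $X^-$, and let $\bar Y'$ be the average of the outputs. For each $i$, the laws of $(\xi,\theta_i,\bar Y)$ and $(\xi,\theta_i,\bar Y')$ are within $2\varepsilon+\gamma(U^c)$ in total variation. As $\bar Y'$ is obtained from $X$ by a Markov kernel, Lemma 4.1(i) gives, for every Borel set $E$,
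$$\mathbb P\big((\xi,\theta_i,\bar Y')\in E\big)\le\Big(2\,\mathbb P\big((\xi,\theta_0,\bar Y')\in E\big)\Big)^{1/2}.$$
So events of vanishing probability for $(\xi,\theta_0,\bar Y)$ also have vanishing probability for $(\xi,\theta_i,\bar Y)$. This proves (8).

*Step 2: the kernel $K$.* Lemma A.2 gives
$$f_{\theta_0}\le e^{\alpha}f_{\theta_1}^pf_{\theta_2}^q,\qquad g_{y_0+v}=e^{\alpha'}g_{y_1}^pg_{y_2}^q.$$
Evaluating at $Y$ and using (8), we obtain
$$0\le\log\frac{g_{y_0+v}(Y)}{g_{y_0}(Y)}+\alpha-\alpha'+o_P(1)=\frac{\langle Z-\xi,v\rangle}{\sqrt2}-\frac{\|v\|^2}2+\alpha-\alpha'+o_P(1). \tag{9}$$

*Step 3: the kernel $K'$.* In the same way,
$$f'_{y_0+v}\le e^{\alpha'}(f'_{y_1})^p(f'_{y_2})^q,\qquad g'_{\theta_0}=e^{\alpha}(g'_{\theta_1})^p(g'_{\theta_2})^q.$$
With $\mathcal R=f'_{y_0}/f'_{y_0+v}$, relation (8) therefore gives
$$\alpha-\alpha'\le\log\mathcal R(X^+)+o_P(1).$$
Let $X^*$ have conditional density $f'_{y_0}$ given $\mathcal A$. Replacing $X^+$ by $X^*$ changes the joint law with $(\xi,G,W)$ by $o(1)$ in total variation. Hence, for every $\eta>0$,
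$$\mathbb P\big(\log\mathcal R(X^*)<\alpha-\alpha'-\eta\big)\to0.$$
On the other hand, data processing for the $\chi^2$ divergence gives $\mathbb E[\mathcal R(X^*)\mid\mathcal A]\le e^{\|v\|^2}$. By Markov's inequality, $\log\mathcal R(X^*)\le\|v\|^2+\eta$ with conditional probability at least $1-e^{-\eta}$. It follows that
$$(1-e^{-\eta})\,\mathbb P\big(\alpha-\alpha'>\|v\|^2+2\eta\big)\to0.$$
In other words, $\alpha-\alpha'\le\|v\|^2+o_P(1)$.

*Step 4: the contradiction.* Inserting this bound into (9) gives
$$\langle\xi,v\rangle\le\langle Z,v\rangle+\|v\|^2+o_P(1).$$
The vector $Z$ is independent of $\mathcal A$. On $\{\|v\|\le M\}$, the event $\langle Z,v\rangle+\|v\|^2\le0$ thus has conditional probability at least $\Phi(-M)$, where $\Phi$ is the normal distribution function. For fixed $M,\eta>0$ we conclude that
$$\Phi(-M)\,\mathbb P\big(\langle\xi,v\rangle>\eta,\ \|v\|\le M\big)\to0.$$
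By the second moment bounds in (7), the positive part of $\langle\xi,v\rangle$ tends to zero in probability and in $L^1$. This contradicts the first part of (7). So $\|r\|_2\to0$ for the original map.

*Step 5: the linear part.* Let $h=h_n$ be arbitrary unit vectors. Since $\chi^2(N(h,I)\mid\gamma)=e-1$, we have $\mathbb P(G+h\notin U)\to0$ and $r(G+h)=o_P(1)$. Consequently
$$\psi(G+h)-\psi(G)=Ah+o_P(1).$$
When $G$ and $G+h$ lie in $U$, the total variation distances between these two parameters in the two experiments differ by at most $2\varepsilon$. These distances are
$$2\Phi\big(\tfrac12\|V^{-1/2}h\|\big)-1\qquad\text{and}\qquad2\Phi\big(\tfrac12\|\psi(G+h)-\psi(G)\|\big)-1.$$
As $\|V^{-1/2}h\|\le\sqrt L$, it follows that $\|Ah\|-\|V^{-1/2}h\|\to0$. The sequence $h_n$ was arbitrary, so $\|A^tA-V^{-1}\|_{\rm op}\to0$. ∎

### 4.3. Proof of Theorem 2.4

The following inequality is an integrated substitute for the Gauss equation. For $x\in S_d$ with eigenvalues $x_i$ and orthonormal eigenvectors $u_i$, put
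$$e_{ij}=(u_iu_j^t+u_ju_i^t)/\sqrt2,\qquad i<j.$$
Let $\Pi$ be the orthogonal projection onto the traceless matrices.

**Lemma 4.2.** *Let $f$ be a $C^2$ map from $S_d$ to a Euclidean space whose first two derivatives grow at most exponentially. For $x\sim\gamma$,*
$$\mathbb E\Big[\sum_{i<j}2(x_i-x_j)^2\|Df(x)e_{ij}\|^2-2d\,\|Df(x)\Pi\|^2\Big]\le4\,\mathbb E\|D^2f(x)\|^2. \tag{10}$$

*Proof.* Both sides are additive over the coordinates of $f$, so let $f$ be real valued, with Hessian $T$. For $i<j$, put $\Omega_{ij}=E_{ij}-E_{ji}$ and $J_{ij}h=\Omega_{ij}h-h\Omega_{ij}$.

Each $J=J_{ij}$ is antisymmetric on $S_d$, so the vector field $u=J^t\nabla f$ is divergence free. The Gaussian integration by parts identity
$$\mathbb E(\langle u,x\rangle-\operatorname{div}u)^2=\mathbb E\|u\|^2+\mathbb E\operatorname{tr}\big((Du)^2\big)$$
therefore becomes
$$\mathbb E\big[\langle\nabla f,Jx\rangle^2-\|J\nabla f\|^2\big]=-\mathbb E\langle(J\otimes J)T,T\rangle. \tag{11}$$

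We sum (11) over $i<j$. The sum does not depend on the orthonormal basis of $\mathbb R^d$ used to define $\Omega_{ij}$. In an eigenbasis of $x$ we have $J_{ij}x=\sqrt2\,(x_j-x_i)e_{ij}$, which produces the first term of (10).

Next, $\sum\Omega_{ij}^2=-(d-1)I$ and $\sum\Omega_{ij}h\Omega_{ij}=h-(\operatorname{tr}h)I$ for $h\in S_d$. Thus $\sum J_{ij}^tJ_{ij}=2d\,\Pi$, which produces the second term.

For the right side, regard $T$ as an element of $(\mathbb R^d)^{\otimes4}$. On $\mathbb R^d\otimes\mathbb R^d$ we have $J_{ij}=\Omega_{ij}\otimes I+I\otimes\Omega_{ij}$, and
$$-\sum_{i<j}\Omega_{ij}\otimes\Omega_{ij}=\sum_{i,j}E_{ij}\otimes E_{ji}-\sum_{i,j}E_{ij}\otimes E_{ij}\le I.$$
Indeed, the first operator on the right exchanges the two factors, and the second is positive semidefinite. The operator $-\sum J_{ij}\otimes J_{ij}$ is a sum of four such operators, acting on different pairs of factors. It is therefore at most $4I$. ∎

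*Proof of Theorem 2.4.* Let $\sigma=\frac12\log(1+\tau)$. We apply Lemma 4.2 to
$$f(x)=\frac{\sqrt d}{\sigma}F(e^H),\qquad H=\frac{\sigma x}{\sqrt d}.$$
The chain rule and Lemma B.1 give $\|Df(x)\|_{\rm op}\le Le^{\|H\|_{\rm op}}$ and
$$\|D^2f(x)\|\le\frac\sigma{\sqrt d}\Big(e^{2\|H\|_{\rm op}}\|D^2F(e^H)\|+Ld^{3/2}e^{\|H\|_{\rm op}}\Big).$$

On the event $\mathcal B=\{\|x\|_{\rm op}\le2\sqrt d\}$ we have $e^H\in B_\tau$. The global bounds on $F$ and the standard estimate
$$\mathbb P(\|x\|_{\rm op}>t\sqrt d)\le2e^{-d(t-\sqrt2)^2/2},\qquad t\ge2,$$
show that $\mathcal B^c$ contributes $o(1)$ to both sides of (10). With $M=\sup_{B_\tau}\|D^2F\|$, the right side of (10) is thus at most
$$C\,(M^2/d+L^2d^2)+o(1). \tag{12}$$

Put $z_i=x_i/\sqrt d$ and $\omega(t)=\big(\sinh(t/2)/(t/2)\big)^2$. By (4) and Lemma B.1, uniformly on $\mathcal B$,
$$\|Df(x)e_{ij}\|^2=\omega\big(\sigma(z_i-z_j)\big)+o(1).$$
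The traceless matrices that are diagonal in the basis $(u_i)$ contribute only $O(d^2)$ to the left side of (10). After division by $d^3$, that side therefore equals
$$\mathbb E\Big[1_{\mathcal B}\,\frac1{d^2}\sum_{i\ne j}\big((z_i-z_j)^2-1\big)\,\omega\big(\sigma(z_i-z_j)\big)\Big]+o(1).$$

Let $S,S'$ be independent semicircular variables of variance $1/2$, so that $\mathbb E(S-S')^2=1$. By Wigner's theorem, the last expression converges to
$$\operatorname{Cov}\big((S-S')^2,\ \omega(\sigma(S-S'))\big).$$
This covariance is positive, because both arguments are strictly increasing functions of $|S-S'|$. Comparison with (12) gives $M^2\ge cd^4$ for large $d$. ∎

### 4.4. Necessity in Theorem 2.1

*Proof of Proposition 2.2.* The matrix $\hat\Sigma=n^{-1}\sum_iX_iX_i^t$ is sufficient. The theorem of [5, 13] states that, for $\Sigma=I$ and $d^3/n\to0$,
$$\mathrm{TV}\big(\mathcal L(\sqrt{n/2}\,(\hat\Sigma-I)),\gamma\big)\to0.$$
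Bounded $d$ is included by passing to a corner of a larger matrix. Conjugation by $\Sigma^{1/2}$ shows that $\sqrt{n/2}\,(\hat\Sigma-\Sigma)$ is within $o(1)$ of $N(0,V_\Sigma)$, uniformly in $\Sigma$. Finally,
$$\|V_\Sigma-V_{\Sigma_0}\|\le\|\Sigma\otimes\Sigma-\Sigma_0\otimes\Sigma_0\|\le2b\sqrt d\,\rho_n\to0,$$
so (A.1) allows us to replace $V_\Sigma$ by $V_{\Sigma_0}$. ∎

*Proof of Proposition 2.5.* Let $\varepsilon\to0$ be a positive upper bound for the Le Cam distance. Comparing two-point experiments and using (A.1), we get
$$2\Phi\big(\tfrac12\|\psi_n(\Sigma)-\psi_n(\Sigma')\|\big)-1\le C\sqrt n\,\|\Sigma-\Sigma'\|+2\varepsilon.$$
For large $n$ and $\sqrt n\,\|\Sigma-\Sigma'\|\le c$, this implies
$$\|\psi_n(\Sigma)-\psi_n(\Sigma')\|\le C\big(\sqrt n\,\|\Sigma-\Sigma'\|+\varepsilon\big).$$
Subdividing segments of the convex set $\Theta_d$ extends the bound to all pairs, with a larger $C$.

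Hence $\psi_n$ is $C\sqrt n$-Lipschitz on a maximal $\varepsilon/\sqrt n$-separated subset of $\Theta_d$, which is finite. Kirszbraun's theorem extends this restriction to a $C\sqrt n$-Lipschitz map $\tilde\psi$ on $S_d$, with values in the span of its finitely many values. On $\Theta_d$ we have $\|\tilde\psi-\psi_n\|\le C\varepsilon$. Thus $\Delta(\mathcal E_{n,d},\mathcal G(\tilde\psi))\to0$.

Define
$$\psi_\Sigma(\theta)=\tilde\psi\big(\Sigma+\sqrt{2/n}\,\theta\big),\qquad F_n(\Sigma)=\sqrt{2/n}\ \mathbb E\psi_\Sigma(G),$$
where $G\sim\gamma$ on $S_d$. Each $\psi_\Sigma$ is $C$-Lipschitz. Let $A_\Sigma$ and $r_\Sigma$ be the terms of its decomposition (3). Differentiating the Gaussian convolution gives
$$DF_n(\Sigma)=A_\Sigma,\qquad\|D^2F_n(\Sigma)\|^2=\frac n2\big\|\mathbb E[r_\Sigma(G)\otimes(G\otimes G-I)]\big\|^2\le n\|r_\Sigma\|_2^2.$$
The Poincaré inequality gives $\|r_\Sigma\|_2\le Cd$. This proves the two bounds on $S_d$.

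Now take any sequence $\Sigma_n\in B_\tau$. Choose $k_n\to\infty$ with $k_n^2d^3/n\to0$, and put $\rho_n=k_nd/\sqrt n$. For large $n$, the ball of radius $\rho_n$ about $\Sigma_n$ lies in $\Theta_d$. In the coordinate $\theta$ it is a centered ball $U_n$ with $\gamma(U_n^c)\le2/k_n^2$.

By Proposition 2.2, Theorem 2.3 applies to $\psi_{\Sigma_n}$ and $V_{\Sigma_n}$. It yields
$$\|r_{\Sigma_n}\|_2\to0,\qquad\|A_{\Sigma_n}^tA_{\Sigma_n}-V_{\Sigma_n}^{-1}\|_{\rm op}\to0.$$
As $\Sigma_n$ was arbitrary, both convergences are uniform on $B_\tau$. ∎

*Proof of necessity.* Suppose that equivalence holds and that $d^4\ge cn$ along a subsequence. Restrict the parameter to the matrices $\Sigma'\oplus I$ with $\Sigma'\in\Theta_k$, where $k=\lfloor(cn)^{1/4}\rfloor$. The restricted covariance experiment is equivalent to $\mathcal E_{n,k}$. We may therefore assume that $d^4\asymp n$.

Then $d\to\infty$, $d^3/n\to0$ and $d\sqrt n\le Cd^3$. Proposition 2.5 and Theorem 2.4 both apply along the subsequence, and give
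$$cd^2\le\sup_{B_\tau}\|D^2F_n\|=o(\sqrt n)=o(d^2).$$
This is a contradiction. ∎

### 4.5. Sufficiency in Theorem 2.1

Assume that $d^4/n\to0$, and let $\psi_n$ be given by (2). Choose $k_n\to\infty$ with $k_n^2d^2/\sqrt n\to0$. Put $\delta=d/\sqrt n$ and $\rho=k_n\delta$.

*Step 1: local equivalence.* For $h\in S_d$, write $\tilde h=\Sigma^{-1/2}h\Sigma^{-1/2}$ and $z=\Sigma^{-1/2}x$. The first two derivatives of $\log p_\Sigma(x)$ in the direction $h$ are
$$\dot\ell=\tfrac12(z^t\tilde hz-\operatorname{tr}\tilde h),\qquad\ddot\ell=\tfrac12\operatorname{tr}\tilde h^2-z^t\tilde h^2z.$$
The corresponding derivatives of $\sqrt{p_\Sigma}$ are $\frac12\dot\ell\sqrt{p_\Sigma}$ and $(\frac14\dot\ell^2+\frac12\ddot\ell)\sqrt{p_\Sigma}$. For $z\sim\gamma$, we have $\mathbb E\dot\ell^2=\frac12\|\tilde h\|^2$ and $\mathbb E\dot\ell^4+\mathbb E\ddot\ell^2\le C\|\tilde h\|^4$. Thus, on $\Theta_d$,
$$\|D\psi_n(\Sigma)h\|^2=\tfrac n2\langle h,V_\Sigma^{-1}h\rangle,\qquad\|D^2\psi_n(\Sigma)[h,h]\|\le C\sqrt n\,\|h\|^2.$$

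On $\{\Sigma\in\Theta_d:\|\Sigma-\Sigma_0\|\le\rho\}$, the map $\psi_n$ is therefore within $C\sqrt n\rho^2\to0$ of its linearization at $\Sigma_0$. By sufficiency, the linearized model is equivalent to the Gaussian model of Proposition 2.2. So $\mathcal E_{n,d}$ and $\mathcal G(\psi_n)$ are asymptotically equivalent on these sets, uniformly in $\Sigma_0$.

*Step 2: localization.* Let $\mathcal N$ be a maximal $\delta$-separated subset of $\Theta_d$. We show that both experiments have an $\mathcal N$-valued estimator whose error is at most $\rho$ with probability tending to one, uniformly in $\Sigma$.

In $\mathcal E_{n,d}$, take a point of $\mathcal N$ nearest to $\hat\Sigma$ and use $\mathbb E\|\hat\Sigma-\Sigma\|^2\le C\delta^2$.

In $\mathcal G(\psi_n)$, maximize the likelihood over $\mathcal N$. If $e^{\mu_i}$ are the eigenvalues of $\Sigma^{-1}S$, then $\int\sqrt{p_\Sigma p_S}=\prod_i\cosh(\mu_i/2)^{-1/2}$. Hence $R_S=\|\psi_n(S)-\psi_n(\Sigma)\|$ satisfies
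$$cn\min\{1,\|S-\Sigma\|^2\}\le R_S^2\le Cn\|S-\Sigma\|^2.$$
Choose $S_*\in\mathcal N$ within $\delta$ of $\Sigma$. If $\|S-\Sigma\|>\rho$ and $n$ is large, then $R_{S_*}\le R_S/2$. The log likelihood ratio of $S$ to $S_*$ is Gaussian, with mean at most $-3R_S^2/8$ and standard deviation at most $3R_S/2$. It is nonnegative with probability at most $e^{-R_S^2/32}$.

A ball of radius $t\ge\delta$ contains at most $(3t/\delta)^{d^2}$ points of $\mathcal N$. We sum over dyadic shells up to distance one and treat the remaining points together. The probability of an error above $\rho$ is at most
$$\sum_{j\ge0}(6\cdot2^jk_n)^{d^2}e^{-c4^jk_n^2d^2}+(C\sqrt n)^{d^2}e^{-cn}\to0.$$

*Step 3: globalization.* Let $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. Steps 1 and 2 hold for both sample sizes, with the same $\rho$ and $\mathcal N$. Consider the experiments
$$\mathcal E_{n_1,d}\otimes\mathcal E_{n_2,d},\qquad\mathcal E_{n_1,d}\otimes\mathcal G(\psi_{n_2}),\qquad\mathcal G(\psi_{n_1})\otimes\mathcal G(\psi_{n_2}).$$
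Consecutive experiments share a factor. Compute the estimator of Step 2 from that factor, and apply to the other factor the local kernel of Step 1 centered at the estimate. By independence, the error is at most the local error plus the probability that localization fails. This works in both directions.

The first experiment is $\mathcal E_{n,d}$, and the last is equivalent to $\mathcal G(\psi_n)$ by sufficiency. This completes the proof of Theorem 2.1. ∎

## A. Some facts on Gaussian measures

If the eigenvalues of $V$ and $V'$ lie in a fixed compact subset of $(0,\infty)$, Pinsker's inequality gives
$$\mathrm{TV}\big(N(0,V)^{\otimes n},N(0,V')^{\otimes n}\big)\le C\sqrt n\,\|V-V'\|. \tag{A.1}$$
If $E=\Gamma^{-1/2}M\Gamma^{-1/2}$ satisfies $\|E\|_{\rm op}\le1/2$, diagonalization gives
$$1+\chi^2\big(N(\mu,\Gamma+M)\mid N(\mu,\Gamma)\big)=\det(I-E^2)^{-1/2}\le e^{\|E\|^2}. \tag{A.2}$$

**Lemma A.1.** *Let $(\mathcal P_j)$ be a filtration, let $\xi$ be $\mathcal P_0$-measurable, and let $U_1,\dots,U_J$ be adapted. Suppose that, given $\mathcal P_{j-1}$, the variable $U_j$ has a positive density $\pi_j$ with respect to a fixed probability measure $\mu$. Suppose also that $\int\pi_j^2\,d\mu\le e^{a_j}$, where the $a_j$ are predictable and $\sum_ja_j\le a_*$ for a constant $a_*$. Then*
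$$1+\chi^2\big(\mathcal L(\xi,U_1,\dots,U_J)\mid\mathcal L(\xi)\otimes\mu^{\otimes J}\big)\le e^{a_*}.$$

*Proof.* Under $d\tilde{\mathbb P}=\prod_j\pi_j(U_j)^{-1}d\mathbb P$, the law of $(\xi,U_1,\dots,U_J)$ is the stated product measure. The process $\prod_{i\le j}\pi_i(U_i)^2e^{-a_i}$ is a $\tilde{\mathbb P}$-supermartingale. Hence $1+\chi^2(\mathbb P\mid\tilde{\mathbb P})\le e^{a_*}$, and data processing finishes the proof. ∎

**Lemma A.2.** *Let $p,q>0$ with $p+q=1$. Put $\theta_0=p\theta_1+q\theta_2$ and $\alpha=\frac{pq}2\|V^{-1/2}(\theta_1-\theta_2)\|^2$. The densities $g_\theta$ of $N(\theta,V)$ satisfy*
$$g_{\theta_0}=e^\alpha g_{\theta_1}^pg_{\theta_2}^q.$$
*For every kernel density $k$, the functions $f_\theta(y)=\int k(x,y)g_\theta(x)\,dx$ satisfy*
$$f_{\theta_0}\le e^\alpha f_{\theta_1}^pf_{\theta_2}^q.$$

*Proof.* Expand the squares for the first assertion, and apply Hölder's inequality for the second. ∎

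## B. Fréchet derivatives of the matrix exponential

We use the divided difference formulas of Daleckii and Krein [8]. See also [17, Appendix B] for a second order expansion by means of the resolvent. The notation $e_{ij}$ and $\omega$ is that of Section 4.3.

**Lemma B.1.** *Let $H\in S_d$ have eigenvalues $\lambda_i$, and form the $e_{ij}$ from its eigenvectors. Then*
$$\|D\exp(H)\|_{\rm op}\le e^{\|H\|_{\rm op}},\qquad\|D^2\exp(H)\|\le d^{3/2}e^{\|H\|_{\rm op}}.$$
*Moreover, $k=D\exp(H)e_{ij}$ satisfies $\langle k,V_{e^H}^{-1}k\rangle=\omega(\lambda_i-\lambda_j)$.*

*Proof.* Expand the resolvent in $e^{H+h}=\frac1{2\pi\mathrm i}\oint e^z(z-H-h)^{-1}dz$ as a Neumann series. In an eigenbasis of $H$ this gives
$$(D\exp(H)h)_{ij}=\exp[\lambda_i,\lambda_j]\,h_{ij},$$
$$(D^2\exp(H)[h,h'])_{ij}=\sum_l\exp[\lambda_i,\lambda_l,\lambda_j]\,(h_{il}h'_{lj}+h'_{il}h_{lj}).$$
The first divided differences are bounded by $e^{\|H\|_{\rm op}}$, and the second by $\frac12e^{\|H\|_{\rm op}}$.

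On the space of all $d\times d$ matrices, the second derivative is a sum of two tensors with $d^3$ nonzero entries each. Restriction to $S_d$ does not increase their norms. This proves both bounds. The last assertion is the identity $\exp[\lambda_i,\lambda_j]^2e^{-\lambda_i-\lambda_j}=\omega(\lambda_i-\lambda_j)$. ∎
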